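# Global well-posedness and blow-up for the stochastic complex Ginzburg–Landau equation on surfaces: the Benjamin–Feir threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Wick-ordered equation $\partial_tu=\alpha\Delta_Au-\beta:\!|u|^{2m-2}u\!:+\sqrt{2\gamma}\,\xi$ on a closed surface, where $\operatorname{Re}\alpha,\operatorname{Re}\beta>0$. For $m\ge3$, pathwise global well-posedness was known only for weak dispersion, $|\arg\alpha|\lesssim m^{-1/2}$. We prove it, with a bound independent of the initial datum, whenever $|\arg\alpha-\arg\beta|\le\frac\pi2+\arccos(1-\frac1m)$. We also prove that it fails when $|\arg\alpha-\arg\beta|\ge\frac\pi2+K(\arg\alpha)\sqrt{\log m/m}$, by constructing self-similar singularities. Hence the equation is pathwise globally well-posed for every $m$ if and only if $\operatorname{Re}(\alpha\bar\beta)\ge0$.

## 1. Introduction

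Let $M$ be a closed orientable Riemannian surface, $\Delta_A\le0$ the magnetic Laplacian of a smooth real 1-form $A$, and $\xi$ complex space-time white noise. For an integer $m\ge2$, consider
$$
\partial_tu=\alpha\Delta_Au-\beta:\!|u|^{2m-2}u\!:+\sqrt{2\gamma}\,\xi,\qquad u(0)=u_0\in\mathcal C^{s_0}(M).\tag{1.1}
$$
Throughout, $\alpha=\alpha_1+i\alpha_2$ and $\beta=\beta_1+i\beta_2$ with $\alpha_1,\beta_1>0$. Also $\gamma\ge0$ and $-\frac2{2m-1}<s_0<0$.

Solutions are those of Robert and Zine [RZ]. They have the form $u=\Psi+v$, where $\Psi$ is the stochastic convolution and $v$ is Hölder continuous for $t>0$. They are limits of the solutions $u_N$ of the renormalized equation with truncated noise. We write
$$
\sigma=m-1,\qquad \Theta_k=\arccos(1-1/k).
$$
Then $\Theta_k\ge\sqrt{2/k}$, and $\Theta_k\sim\sqrt{2/k}$ as $k\to\infty$.

### Known results

The main theorem of [RZ] (Theorem 1.3 there) gives global well-posedness if $2m-1<2+2(r^2+r\sqrt{1+r^2})$, where $r=\alpha_1/|\alpha_2|$. Equivalently,
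$$
|\arg\alpha|<\Theta_{m-1/2}.\tag{1.2}
$$
On the flat torus the following is known.

- Trenberth [Tr] proved global well-posedness under (1.2). When $\arg\alpha=\arg\beta$, he also proved it for Gibbs-almost every initial datum.
- Matsuda [Ma] removed (1.2) for $m=2$.
- Chen, Chen and Liu [CCL] obtained bounds independent of the initial datum under (1.2). They note that the argument removing (1.2) works only for $m=2$.

Without noise, the classical conditions for global regularity are those in (1.4) below, with strict inequalities [DGL, GV]. Self-similar singularities of the noise-free equation were found numerically by Plecháč and Šverák [PS]. Dahne and Figueras [DF] gave computer-assisted existence proofs for specific parameters with $\beta_1=0$, in dimensions one and three. Constructions such as [MZ] concern the opposite sign $\beta_1<0$. I know of no previous proof of blow-up in dimension two with $\alpha_1,\beta_1>0$.

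### New results

Let $\mathcal L_m$ be the set of $(\alpha,\beta)$ for which zero is the only bounded solution on $(-\infty,0]\times\mathbb R^2$ of
$$
\partial_tw=\alpha\Delta w-\beta f(w),\qquad f(w)=|w|^{2\sigma}w.\tag{1.3}
$$

**Theorem A (global well-posedness).** *Let $m\ge2$.*

*(i) The set $\mathcal L_m$ is open and contains every $(\alpha,\beta)$ such that*
$$
|\arg\alpha|\le\Theta_{m-1}\qquad\text{or}\qquad|\arg\alpha-\arg\beta|\le\frac\pi2+\Theta_m.\tag{1.4}
$$

*(ii) Let $(\alpha,\beta)\in\mathcal L_m$. Almost surely, for all $u_0\in\mathcal C^{s_0}$ and all $T>0$, the solutions $u$ and $u_N$ exist on $[0,T]$, $u_N\to u$ in $C([0,T];\mathcal C^{s_0})$, and*
$$
\|u(t)-\Psi(t)\|_{L^\infty}\le Ct^{-\frac1{2m-2}}+Z_T,\qquad0<t\le T.
$$
*The constant $C$ and the random variable $Z_T$ do not depend on $u_0$, and $Z_T$ has finite moments of all orders.*

Region (1.4) strictly contains (1.2). In the square of possible values of $(\arg\alpha,\arg\beta)$, region (1.2) occupies a fraction $O(m^{-1/2})$. Region (1.4) occupies more than $3/4$ for every $m$, and the whole square for $m=2$. It includes the Gibbs case for every degree and every dispersion.

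**Theorem B (blow-up).** *There is a constant $K$, depending only on $\arg\alpha$, with the following property. Suppose*
$$
|\arg\alpha-\arg\beta|\ge\frac\pi2+K\sqrt{\frac{\log m}m}.\tag{1.5}
$$
*Fix $x_0\in M$. Almost surely, for every sufficiently small $T>0$, there is $u_0\in C^\infty(M)$ whose solution exists on $[0,T)$ and satisfies*
$$
\lim_{t\uparrow T}\,(T-t)^{\frac1{2m-2}}\,|(u-\Psi)(t,x_0)|\in(0,\infty).
$$

Call (1.1) *pathwise globally well-posed* if, almost surely, every initial datum gives a global solution. This is the property that [RZ, Proposition 4.4] establishes under (1.2). Theorems A and B immediately give the following.

**Corollary C.** *Equation (1.1) is pathwise globally well-posed for every $m\ge2$ if and only if*
$$
\alpha_1\beta_1+\alpha_2\beta_2\ge0.
$$
*Otherwise this property fails for all sufficiently large $m$.*

The boundary $\alpha_1\beta_1+\alpha_2\beta_2=0$ is the Benjamin–Feir–Newell line of the physics literature [AK].

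Two questions are left open. First, for fixed $\alpha$ the corrections to $\pi/2$ in (1.4) and (1.5) differ by a factor of order $\sqrt{\log m}$. Second, for $\gamma>0$ the datum in Theorem B depends on the noise. We do not claim that a fixed datum blows up with positive probability.

### Methods and credit

Deriving a priori bounds from a Liouville theorem follows Poláčik, Quittner and Souplet [PQS]. Chevyrev and Gubinelli [CG] developed the principle that noise is negligible at the scale of a large field, for singular equations driven by the real heat operator. Our Liouville theorem localizes the functionals of [DGL, GV].

For Theorem B we use $1/m$ as a small parameter. The profile consists of a concentrated solution of Liouville's equation and a long, nearly harmonic neck. The appearance of Liouville's equation at large powers is familiar from the planar Lane–Emden problem [AG]. A large power is also used in [O], for a Schrödinger equation in dimension twelve. We find the profile by Ważewski's shooting method and transfer it to $M$ by inner–outer gluing, in the spirit of [DPW].

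## 2. Preliminaries

Let $S(t)=e^{t\alpha\Delta_A}$, and let $\mathcal C^s$ be the closure of $C^\infty(M)$ in $B^s_{\infty,\infty}$. The remainder $v=u-\Psi$ is a mild solution of
$$
\partial_tv=\alpha\Delta_Av-\beta f(v)+P_\Xi(v),\qquad P_\Xi(v)=\sum_{\substack{j\le m,\ k\le m-1\\ j+k\le2\sigma}}\Xi_{jk}\,v^j\bar v^k,\tag{2.1}
$$
where $\Xi_{jk}=-\beta\binom mj\binom{m-1}k:\!\Psi^{m-j}\bar\Psi^{m-1-k}\!:$. Likewise $u_N-\Psi_N$ solves (2.1) with coefficients $\Xi^N$ built from the truncation $\Psi_N$. We will treat (2.1) for arbitrary $\Xi$.

Fix $\varepsilon>0$ small and $q<\infty$ large, so that (R3) below applies and
$$
5\varepsilon+\frac2q\le\frac1{2\sigma}.\tag{2.2}
$$
Write $[g]$ for the Hölder seminorm of exponent $2\varepsilon$, so that $\|g\|_{\mathcal C^{2\varepsilon}}\simeq\|g\|_\infty+[g]$. Put
$$
|\Xi(t)|=\max_{j,k}\|\Xi_{jk}(t)\|_{\mathcal C^{-\varepsilon}},\qquad\|\Xi\|_I=\big\||\Xi|\big\|_{L^q(I)}.
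$$
We use three facts from [RZ].

**(R1)** (Proposition 3.4.) For all $\varepsilon'>0$ and $p,T<\infty$, almost surely $\Xi^N\to\Xi$ in $L^p([0,T];\mathcal C^{-\varepsilon'})$ and $\Psi_N\to\Psi$ in $C([0,T];\mathcal C^{-\varepsilon'})$. These norms of $\Xi$ have finite moments of all orders.

**(R2)** (Corollary 2.6, Lemmas 2.7 and 2.8.) For any small $\varepsilon>0$ and $0<t\le1$,
$$
\|S(t)g\|_\infty+t^\varepsilon[S(t)g]\le C\|g\|_\infty,\qquad\|S(t)g\|_{\mathcal C^{2\varepsilon}}\le Ct^{-3\varepsilon/2}\|g\|_{\mathcal C^{-\varepsilon}}.
$$
Moreover $\|g_1g_2\|_{\mathcal C^{-\varepsilon}}\le C\|g_1\|_{\mathcal C^{-\varepsilon}}\|g_2\|_{\mathcal C^{2\varepsilon}}$.

**(R3)** (Proposition 4.1.) Given $v(0)\in\mathcal C^{s_0}$ and $\Xi\in L^q([0,1];\mathcal C^{-\varepsilon})$, equation (2.1) has a unique solution in $C([0,T];\mathcal C^{s_0})\cap C((0,T];\mathcal C^{2\varepsilon})$ with $\sup_tt^{\varepsilon-s_0/2}\|v(t)\|_{\mathcal C^{2\varepsilon}}<\infty$. The time $T>0$ depends only on bounds for the norms of the data, and the solution is locally Lipschitz in the data.

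For $h>0$, the norm $\|g\|_h=\|g\|_\infty+h^{2\varepsilon}[g]$ is submultiplicative. Let $h\le1$. Since $P_\Xi$ has degree at most $2\sigma$, (R2) gives
$$
\|P_\Xi(v)\|_{\mathcal C^{-\varepsilon}}\le C_R|\Xi|\,h^{-2}\big(1+h^{1/\sigma}[v]\big)\qquad\text{if }\|v\|_\infty\le Rh^{-1/\sigma},\tag{2.3}
$$
and
$$
\|P_\Xi(v)-P_\Xi(v')\|_{\mathcal C^{-\varepsilon}}\le C_R|\Xi|\,h^{-2-2\varepsilon+1/\sigma}\|v-v'\|_h\qquad\text{if }\|v\|_h,\|v'\|_h\le Rh^{-1/\sigma}.\tag{2.4}
$$

On $\mathbb R^2$, the operator $e^{t\alpha\Delta}$ has the Schwartz kernel $(4\pi\alpha t)^{-1}e^{-|x|^2/(4\alpha t)}$. By Duhamel's formula, a bounded distributional solution of (1.3) on $(-\infty,0]\times\mathbb R^2$ is smooth, with all derivatives bounded. The bounds depend on $\|w\|_\infty$ and are locally uniform in $(\alpha,\beta)$.

## 3. The Liouville theorem: proof of Theorem A(i)

**Openness.** Let $(\alpha_n,\beta_n)\notin\mathcal L_m$ converge to $(\alpha,\beta)$. Using translations and the scaling $w\mapsto h^{1/\sigma}w(h^2t,hx)$, choose solutions $w_n$ on $(-\infty,0]\times\mathbb R^2$ with $|w_n|\le1$ and $|w_n(0,0)|\ge\frac12$. A subsequence converges locally smoothly to a nonzero bounded solution. Thus $(\alpha,\beta)\notin\mathcal L_m$.

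Now assume (1.4), and let $w$ be a bounded solution on $(-\infty,0]\times\mathbb R^2$. By time translation it suffices to show $w(0,\cdot)=0$. Put
$$
\chi(x)=\exp\big(-\sqrt{1+|x|^2/R^2}\big).
$$
Then $|\nabla\chi|\le\chi/R$, $|\Delta\chi|\le C\chi/R^2$ and $\int\chi=CR^2$. Constants below do not depend on $R$.

**Lemma 3.1.** *Let $p\ge2$ be even, $\operatorname{Re}z>0$ and $|\arg z|\le\Theta_{p/2}$. Then*
$$
D_{z,p}:=\operatorname{Re}\big(z\nabla w\cdot\nabla(|w|^{p-2}\bar w)\big)\ge0,
$$
*and for every $z'\in\mathbb C$,*
$$
\Big|\int\operatorname{Re}\big(z'|w|^{p-2}\bar w\nabla w\big)\cdot\nabla\chi\Big|\le\frac12\int D_{z,p}\chi+\frac{C_{z,z',p}}{R^2}\int|w|^p\chi.
$$

*Proof.* Write $z=z_1+iz_2$, $z'=z_1'+iz_2'$ and $\bar w\nabla w=X+iY$. Let $k=(p-2)z_2/(2z_1)$. The hypothesis $z_1\ge(1-2/p)|z|$ is equivalent to $k^2\le p-1$. Where $w\ne0$,
$$
D_{z,p}=z_1|w|^{p-4}\big(|Y-kX|^2+(p-1-k^2)|X|^2\big)\ge0.
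$$
Where $w=0$, nonnegativity is clear. Next,
$$
\operatorname{Re}\big(z'|w|^{p-2}\bar w\nabla w\big)=\frac{z_1'-kz_2'}p\nabla|w|^p-z_2'|w|^{p-2}(Y-kX).
$$
Integrate the first term by parts. The second is at most $C|w|^{p/2}D_{z,p}^{1/2}$ in modulus, so Young's inequality finishes the proof. ∎

Suppose $p$ is even and $|\arg\alpha|\le\Theta_{p/2}$. This always holds for $p=2$. Put $y(t)=\int|w|^p\chi$. Testing (1.3) with $|w|^{p-2}\bar w\chi$ and using the lemma gives
$$
\frac1py'+\frac12\int D_{\alpha,p}\chi+\beta_1\int|w|^{p+2\sigma}\chi\le CR^{-2}y.\tag{3.1}
$$
By Young's inequality, $(C+1)R^{-2}|w|^p\le\beta_1|w|^{p+2\sigma}+C'R^{-2-p/\sigma}$. Hence $\frac1py'+R^{-2}y\le CR^{-p/\sigma}$. Since $y$ is bounded on $(-\infty,0]$, it follows that $y\le CR^{2-p/\sigma}$. Integrating (3.1) then gives
$$
\int_{-R^2}^0\int\big(D_{\alpha,p}+|w|^{p+2\sigma}\big)\chi\le CR^{2-p/\sigma}.\tag{3.2}
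$$

**Case 1: $|\arg\alpha|\le\Theta_{m-1}$.** Take $p=2\sigma$. Letting $R\to\infty$ in (3.2) shows that $|w|^p\in L^2((-\infty,0]\times\mathbb R^2)$. By (3.1) and Gronwall's lemma,
$$
y(0)\le CR^{-2}\int_{-R^2}^0\int|w|^p\chi.
$$
The functions $R^{-2}\mathbf 1_{[-R^2,0]}\chi$ are bounded in space-time $L^2$ and tend to zero uniformly, hence weakly. So $y(0)\to0$ as $R\to\infty$, and $w(0,\cdot)=0$.

**Case 2: the second condition of (1.4).** After scaling $x$ and $w$, and conjugating if necessary, we may assume $\alpha=e^{i\theta}$ with $\theta\ge0$ and $\bar\beta=e^{i\psi}$. Write $\Theta=\Theta_m$. By Case 1 we may assume $\theta>\Theta$. By hypothesis, $\theta+\psi\le\frac\pi2+\Theta$.

We claim that there are $\lambda>0$ and $z,\zeta\in\mathbb C$ with $z\neq0$ and
$$
\lambda\alpha+\bar\beta=z+\zeta,\qquad\arg z=\Theta,\qquad|\zeta|^2\le4\lambda\alpha_1\beta_1.\tag{3.3}
$$
If $\psi<\Theta$, choose $\lambda$ with $\arg(\lambda\alpha+\bar\beta)=\Theta$ and take $\zeta=0$. Otherwise put $s_1=\sin(\theta-\Theta)>0$ and $s_2=\sin(\psi-\Theta)\ge0$. Then
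$$
\alpha_1\beta_1-s_1s_2=\cos\Theta\,\cos(\theta+\psi-\Theta)\ge0.
$$
Take $\lambda=\alpha_1\beta_1/s_1^2$ and
$$
z=\big(\lambda\cos(\theta-\Theta)+\cos(\psi-\Theta)\big)e^{i\Theta},\qquad\zeta=i(\lambda s_1+s_2)e^{i\Theta}.
$$
Since $s_2\le\lambda s_1$, we get $|\zeta|^2\le4\lambda^2s_1^2=4\lambda\alpha_1\beta_1$. This proves (3.3).

Write $f=f(w)$, and set
$$
E=\frac12|\nabla w|^2+\frac\lambda{2m}|w|^{2m},\qquad G=\Delta w-\frac{\bar\zeta}{2\alpha_1}f.
$$
Integration by parts gives
$$
\frac d{dt}\int E\chi=-\int\operatorname{Re}\big[w_t\overline{(\Delta w-\lambda f)}\big]\chi-\int\operatorname{Re}(w_t\nabla\bar w)\cdot\nabla\chi.
$$
By (3.3),
$$
\begin{aligned}
\operatorname{Re}\big[w_t\overline{(\Delta w-\lambda f)}\big]&=\alpha_1|\Delta w|^2+\lambda\beta_1|f|^2-\operatorname{Re}\big[(z+\zeta)\bar f\Delta w\big]\\
&\ge\alpha_1|G|^2-\operatorname{Re}(z\bar f\Delta w).
\end{aligned}
$$
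Also $w_t-\alpha G$ is a constant multiple of $f$. Integrating $\operatorname{Re}(z\bar f\Delta w)\chi$ by parts, we obtain, for some constant $z'$,
$$
\frac d{dt}\int E\chi\le-\int\big(\alpha_1|G|^2+D_{z,2m}\big)\chi+\frac1R\int|G||\nabla w|\chi+\Big|\int\operatorname{Re}(z'\bar f\nabla w)\cdot\nabla\chi\Big|.
$$
By Young's inequality and Lemma 3.1 with $p=2m$, the right side is at most $CR^{-2}\int E\chi$. Gronwall's lemma and (3.2) with $p=2$ now give
$$
\int E(0)\chi\le CR^{-2}\int_{-R^2}^0\int E\chi\le CR^{-2/\sigma}\longrightarrow0.
$$
Hence $w(0,\cdot)=0$. ∎

## 4. The a priori bound: proof of Theorem A(ii)

**Proposition 4.1.** *Let $(\alpha,\beta)\in\mathcal L_m$. There is $C$ such that, for all $t\in(0,1]$, all $\Xi$, and all mild solutions $v\in C((0,t];\mathcal C^{2\varepsilon})$ of (2.1),*
$$
\|v(t)\|_\infty\le C\big(t^{-1/(2\sigma)}+\|\Xi\|_{[0,t]}^2\big).
$$

*Proof.* Suppose that $(t_n,\Xi_n,v_n)$ violates the bound with $C=n$.

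*Choice of scale.* Let $s_n$ maximize $(s-t_n/2)\|v_n(s)\|_\infty^{2\sigma}$ on $[t_n/2,t_n]$, and let $D_n$ be the maximum. Put $h_n=\|v_n(s_n)\|_\infty^{-\sigma}$. Then $D_n\ge n^{2\sigma}/2$ and $\|v_n(s_n)\|_\infty\ge\|v_n(t_n)\|_\infty$. Consequently
$$
h_n\to0,\qquad\delta_n:=h_n^{1/(2\sigma)}\|\Xi_n\|_{[0,t_n]}\le n^{-1/2}.
$$
Maximality also gives
$$
\|v_n(s)\|_\infty\le2h_n^{-1/\sigma}\qquad\text{for }s_n-\tfrac12D_nh_n^2\le s\le s_n.\tag{4.1}
$$

*The noise is negligible.* Fix $T>1$ and let $a_n=s_n-Th_n^2$, with $n$ large. On $[a_n,s_n]$ write $v_n=y_n+r_n$, where
$$
y_n(t)=S(t-a_n)v_n(a_n)-\beta\int_{a_n}^tS(t-s)f(v_n)\,ds,\qquad r_n(t)=\int_{a_n}^tS(t-s)P_{\Xi_n}(v_n)\,ds.
$$
By (R2) and (4.1),
$$
h_n^{1/\sigma}\big(\|y_n(t)\|_\infty+(t-a_n)^\varepsilon[y_n(t)]\big)\le C_T.\tag{4.2}
$$
Let $Y_n=\sup_{a_n<t\le s_n}h_n^{1/\sigma}(t-a_n)^\varepsilon[v_n(t)]$, which is finite. By (2.3), Hölder's inequality and (2.2),
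$$
\begin{aligned}
h_n^{1/\sigma}\|r_n(t)\|_{\mathcal C^{2\varepsilon}}&\le Ch_n^{1/\sigma-2}(1+Y_n)\int_{a_n}^t(t-s)^{-3\varepsilon/2}(s-a_n)^{-\varepsilon}|\Xi_n(s)|\,ds\\
&\le C_Th_n^{1/\sigma-5\varepsilon-2/q}\|\Xi_n\|_{[0,t_n]}(1+Y_n)\le C_T\delta_n(1+Y_n).
\end{aligned}
$$
Thus $Y_n\le C_T+C_T\delta_n(1+Y_n)$. So $Y_n$ stays bounded, and $h_n^{1/\sigma}r_n\to0$ uniformly.

*Passage to the limit.* Let $x_n$ be a maximum point of $|v_n(s_n,\cdot)|$. Identify $T_{x_n}M$ isometrically with $\mathbb R^2$ and set
$$
w_n(\tau,x)=h_n^{1/\sigma}v_n\big(s_n+h_n^2\tau,\exp_{x_n}(h_nx)\big).
$$
Define $\tilde w_n$ in the same way from $y_n$. On $[-T,0]$ we have $w_n-\tilde w_n\to0$ uniformly, and
$$
\partial_\tau\tilde w_n=\alpha L_n\tilde w_n-\beta f(w_n)
$$
in distributions. Here $L_n$ is $h_n^2\Delta_A$ in the rescaled coordinates. Its coefficients converge in $C^\infty_{\rm loc}$ to those of $\Delta$.

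By (4.2), the $\tilde w_n$ are uniformly bounded and uniformly Hölder in space for $\tau\in[1-T,0]$. By the equation, their spatial mollifications at any fixed scale are locally Lipschitz in time, uniformly in $n$. Hence the $\tilde w_n$ are locally equicontinuous.

A diagonal argument in $T$ gives a subsequence of $w_n$ converging locally uniformly on $(-\infty,0]\times\mathbb R^2$. The limit $w$ solves (1.3), with $|w|\le2$ and $|w(0,0)|=1$. This contradicts $(\alpha,\beta)\in\mathcal L_m$. ∎

*Proof of Theorem A(ii).* Work on the event of probability one given by (R1). Apply Proposition 4.1 on $(\max(t-1,0),t]$. As long as $v$ exists and $t\le T$, this gives the stated bound with $Z_T=C(1+\|\Xi\|_{[0,T]}^2)$. The same bound holds for $u_N-\Psi_N$ with $\Xi^N$ in place of $\Xi$, and $\sup_N\|\Xi^N\|_{[0,T]}<\infty$.

Since $L^\infty\subset\mathcal C^{s_0}$, after a first application of (R3) we can iterate it up to time $T$ with a fixed step independent of $N$. This gives global existence. Continuous dependence on each of the finitely many steps gives $u_N\to u$. ∎

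## 5. A self-similar singularity

**Theorem 5.1.** *Assume (1.5), with $K=K(\arg\alpha)$ large. There are $b\in\mathbb C$ with $\operatorname{Re}b=\frac1{2\sigma}$ and a radial $U\in C^\infty(\mathbb R^2)$ with $U(0)\ne0$ such that*
$$
u_*(t,x)=(-t)^{-b}\,U\big(x/\sqrt{-t}\big)
$$
*solves (1.3) for $t<0$, and*
$$
|\nabla^kU(y)|\le C(1+|y|)^{-1/\sigma},\qquad k=0,1,2.\tag{5.1}
$$

### 5.1. Reduction to a first-order system

After conjugating if necessary, write $\theta=\arg\alpha$ and $\theta-\arg\beta=\frac\pi2+\vartheta$. Then $0<\vartheta<\theta<\frac\pi2$. Put
$$
\kappa=\cot\vartheta,\qquad\nu=1+i\kappa,\qquad a=|\nu|^{-2}=\sin^2\vartheta,\qquad\eta=|\nu|^2/\sigma.
$$
Since $\arg(-\beta/\alpha)=\arg\nu$, scaling space and amplitude reduces us to $|\alpha|=1$ and $\beta/\alpha=-\nu/\sigma$.

By (1.5), $|\nu|^2\le\pi^2m/(4K^2\log m)$. Hence for $K\ge2$,
$$
\eta\,(1+\log|\nu|)\le CK^{-2}\tag{5.2}
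$$
with an absolute constant $C$.

Write $U(y)=Q(s)$ with $s=|y|^2/4$. The profile equation is
$$
(sQ')'=\bar\alpha(sQ'+bQ)-\frac\nu\sigma|Q|^{2\sigma}Q.\tag{5.3}
$$
We use two real parameters $L$ and $\omega$, defined by
$$
Q(0)=e^{L/(2\sigma)},\qquad B:=\sigma b=\tfrac12+i\omega.
$$
Integrate (5.3) from $0$ and divide by $s$. The resulting equation for $Q'$ is a contraction on a ball of $C([0,s_*])$ for small $s_*$. This gives a local $C^1$ solution, depending continuously on $(L,\omega)$.

Set $\tau=\log s$, $z=-\sigma sQ'/Q$ and $H=s|Q|^{2\sigma}$. Then (5.3) becomes
$$
\dot z=\nu H+\frac{z^2}\sigma+\bar\alpha e^\tau(z-B),\qquad\dot H=(1-2\operatorname{Re}z)H.\tag{5.4}
$$
As $\tau\to-\infty$, we have $z=O(e^\tau)$ and $H\sim e^{\tau+L}$. Conversely, as long as $(z,H)$ exists, $Q=Q(0)\exp(-\sigma^{-1}\int_{-\infty}^\tau z)$ solves (5.3).

Write $z=x+i\kappa y$ and $\bar\alpha e^\tau(z-B)=g_1+i\kappa g_2$, with $x,y,g_1,g_2$ real. In the shifted time $\varsigma=\tau+L$, system (5.4) reads
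$$
\dot x=H+\eta\big(ax^2-(1-a)y^2\big)+g_1,\qquad\dot y=H+2a\eta xy+g_2,\qquad\dot H=(1-2x)H.\tag{5.5}
$$
If $H$, $g_1$ and $g_2$ are dropped, the solution starting at $(1,1)$ is, in the slow time $t=\eta\varsigma$,
$$
x_*(t)=\frac{1-t}{a(1-t)^2+1-a},\qquad y_*(t)=\frac1{a(1-t)^2+1-a}.
$$
Let $c=\frac14\cos^2\theta$. Since $1-a\ge4c$, these functions and their derivatives are bounded on $[0,1]$ in terms of $\theta$. Also $x_*(t)\ge1-t$ there. Therefore
$$
x_*(\tfrac14)\ge\tfrac34,\qquad x_*(1-c)\le\tfrac14,\qquad\int_0^t(2x_*-1)\ge t-t^2\ge ct\quad(0\le t\le1-c).\tag{5.6}
$$

### 5.2. The bubble and the neck

**Lemma 5.2.** *There are $\eta_0,C_1>0$, depending only on $\theta$, with the following property. Let $0\le a\le\sin^2\theta$, $0<\eta\le\eta_0$ and $\frac14\le\eta L\le1-c$. Let $g_1,g_2$ be any piecewise continuous functions on $(-\infty,L]$ with*
$$
|g_1|+|g_2|\le C_0\sqrt\eta\,e^{(\varsigma-L)/2},\qquad C_0=1+\tan\theta.
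$$
*Suppose $(x,y,H)$ solves (5.5) near $-\infty$, with $x,y=O(e^\varsigma)$ and $e^{-\varsigma}H\to1$. Then it extends to $(-\infty,L]$, satisfies $|x|+|y|\le C_1$ there, and*
$$
H(\varsigma)\le C_1e^{-c/(16\eta)},\qquad|x(\varsigma)-x_*(\eta\varsigma)|\le\tfrac1{16}\qquad\text{for }L/2\le\varsigma\le L.
$$

*Proof. The bubble.* We have
$$
H=\exp\Big(\varsigma-2\int_{-\infty}^\varsigma x\Big).\tag{5.7}
$$
The bound $|x|+|y|\le e^{\varsigma/2}$ holds near $-\infty$. While it holds and $\varsigma\le0$, we have $H\le e^{\varsigma+4}$. Integrating (5.5) then gives
$$
|x|+|y|\le(2e^4+\eta)e^\varsigma+2C_0\sqrt\eta\,e^{\varsigma/2}.
$$
For small $\eta$ and $\varsigma\le-12$, this is at most $\frac12e^{\varsigma/2}$. So the bound persists on $(-\infty,-12]$.

Take any sequence of admissible data with $\eta\to0$. By Arzelà–Ascoli and dominated convergence, a subsequence converges uniformly on $(-\infty,-12]$ to a solution of (5.7) and $\dot x=\dot y=H$ that vanishes at $-\infty$. For this limit, $x-y$ and $H-x(1-x)$ are constant, hence zero. With the normalization (5.7), the limit is
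$$
x=y=(1+e^{-\varsigma})^{-1},\qquad H=x(1-x).\tag{5.8}
$$
By continuous dependence, for each fixed $S$ the solution converges to (5.8) uniformly on $(-\infty,S]$ as $\eta\to0$. The convergence is uniform in the admissible data.

*The neck.* Given $\epsilon_1>0$, choose $S$ large and then $\eta_0$ small, so that $S\le L/2$, $|x|+|y|\le3$ on $(-\infty,S]$, and
$$
|x(S)-1|+|y(S)-1|+H(S)\le\epsilon_1.
$$
For $S\le\varsigma\le L$ put
$$
E(\varsigma)=|x(\varsigma)-x_*(\eta(\varsigma-S))|+|y(\varsigma)-y_*(\eta(\varsigma-S))|.
$$
While $E\le c/4$, the equation for $H$ and (5.6) give
$$
H(\varsigma)\le\epsilon_1e^{-c(\varsigma-S)/2}.\tag{5.9}
$$
The equations for $x$ and $y$ then give
$$
E(\varsigma)\le\epsilon_1+\frac{4\epsilon_1}c+2C_0\sqrt\eta+C\eta\int_S^\varsigma E.
$$
Since $\eta L\le1$, Gronwall's lemma yields $E\le C(\epsilon_1+\sqrt\eta)$, with $C$ depending only on $\theta$. Fix $\epsilon_1$ and $\eta_0$ so that this is at most $c/8\le1/32$. The bounds then persist up to $L$.

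Decrease $\eta_0$ so that $|x_*(\eta\varsigma)-x_*(\eta(\varsigma-S))|\le1/32$. The lemma follows, using (5.9) and $L/2\ge1/(8\eta)$. ∎

### 5.3. Shooting: proof of Theorem 5.1

Let $\lambda=\eta L$ and $\Omega=(C_1+2)|\nu|$. We let the parameters range over the rectangle
$$
\mathcal R=\big\{(\lambda,\omega):\tfrac14\le\lambda\le1-c,\ |\omega|\le\Omega\big\}.
$$
In Steps 1–3, constants depend only on $\theta$. We write $o(1)$ for a quantity that tends to zero as $K\to\infty$, uniformly in $m$, $\beta$ and $(\lambda,\omega)$.

Put $W=e^{\tau/2}(z-B)$. It tends to zero as $\tau\to-\infty$, uniformly on $\mathcal R$. Let $\tau_e\le\infty$ be the first time at which $|W|=\sqrt\eta$. The solution of (5.4) cannot cease to exist before or at a finite $\tau_e$, because $z$ stays locally bounded and $H$ solves a linear equation.

We claim that $\tau_e=\infty$ somewhere in $\mathcal R$. Suppose instead that $\tau_e$ is finite everywhere.

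*Step 1: bounds up to the exit time.* For $\tau\le\tau_e$ we have $|\bar\alpha e^\tau(z-B)|\le\sqrt\eta\,e^{\tau/2}$. Also $1/\kappa\le\tan\theta$. Extend $g_1$ and $g_2$ by zero after $\tau_e$. Lemma 5.2 then describes our solution up to $\tau'=\min(\tau_e,0)$.

If $\tau_e>0$, then $|z-B|\le\sqrt\eta\,e^{-\tau/2}$ on $[0,\tau_e]$. Since $\operatorname{Re}B=\frac12$, on this interval $H\le e^{4\sqrt\eta}H|_{\tau=0}$, and $z$ moves by at most $2\sqrt\eta$. In all cases,
$$
|z|\le(C_1+1)|\nu|\qquad\text{for }\tau\le\tau_e.\tag{5.10}
$$
It follows that $\sqrt\eta=|W(\tau_e)|\le C|\nu|e^{\tau_e/2}$. By (5.2),
$$
\eta|\tau'|\le2\eta\log\big(C|\nu|/\sqrt\eta\big)=o(1).
$$
In particular $\tau'\ge-L/2$. For large $K$, Lemma 5.2 and (5.2) now give
$$
|\nu|H(\tau_e)\le C|\nu|e^{-c/(16\eta)}\le\eta,\qquad|\operatorname{Re}z(\tau')-x_*(\lambda)|\le\tfrac18.\tag{5.11}
$$

*Step 2: the exit is transversal.* From (5.4),
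$$
\dot W=\big(\tfrac12+\bar\alpha e^\tau\big)W+e^{\tau/2}\big(\nu H+z^2/\sigma\big).
$$
By (5.10) and (5.11), at $\tau=\tau_e$ we have, for large $K$,
$$
\frac d{d\tau}|W|\ge\big(\tfrac12+e^\tau\cos\theta\big)\sqrt\eta-Ce^{\tau/2}\eta\ge e^{\tau/2}\big(\sqrt{2\eta\cos\theta}-C\eta\big)>0.
$$
Hence $\tau_e$ and $\Phi:=W(\tau_e)$ are continuous on $\mathcal R$.

*Step 3: signs on the boundary.* By (5.10), $\operatorname{Im}\Phi>0$ when $\omega=-\Omega$, and $\operatorname{Im}\Phi<0$ when $\omega=\Omega$.

When $\lambda=\frac14$, (5.6) and (5.11) give $\operatorname{Re}z(\tau')\ge\frac58$. This forces $\tau_e<0$, since otherwise $|z(0)-B|\le\sqrt\eta<\frac18$. Thus $\tau'=\tau_e$ and $\operatorname{Re}\Phi>0$. When $\lambda=1-c$, we have $\operatorname{Re}z(\tau')\le\frac38$, and the same argument gives $\operatorname{Re}\Phi<0$.

By the Poincaré–Miranda theorem, $\Phi$ vanishes somewhere in $\mathcal R$. This contradicts $|\Phi|=\sqrt\eta$ and proves the claim.

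*Step 4: the profile.* Take parameters with $\tau_e=\infty$. Then $Q$ is global and $z=B+O(e^{-\tau/2})$, so $H$ has a finite limit at $+\infty$. For $s\ge1$ this gives $|Q|+|sQ'|\le Cs^{-1/(2\sigma)}$. Equation (5.3) gives the same bound for $|sQ''|$.

The function $U(y)=Q(|y|^2/4)$ is $C^1$ and solves
$$
\alpha\Delta U-\tfrac12y\cdot\nabla U-bU=\beta f(U)
$$
in distributions on $\mathbb R^2$. It is smooth by elliptic regularity, and the bounds on $Q$ give (5.1). ∎

## 6. Blow-up on the surface: proof of Theorem B

Fix $U$ and $b$ from Theorem 5.1. Constants may now depend on $m,\alpha,\beta,M,A,\varepsilon,q$. We place the singularity at time $0$ and write $\ell=\sqrt{-t}$. Let $V(t,x)=-\beta Df(u_*(t,x))$, a real-linear map of $\mathbb C$. By (5.1),
$$
|\nabla^ku_*|\le C\ell^{-1/\sigma-k}(1+|x|/\ell)^{-1/\sigma}\quad(k\le2),\qquad\|V(t)\|_\ell\le C\ell^{-2}.\tag{6.1}
$$

### 6.1. The linearized equation on the plane

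The next lemma needs no stability property of $U$, because it does not prescribe initial data.

**Lemma 6.1.** *There are $\delta\in(0,\frac1{4\sigma})$ and $C$ such that the following holds, with $d=\frac1\sigma-\delta$. Let $T>0$, and let $F\in C([-T,0);C_0(\mathbb R^2))$ satisfy $\|F(t)\|_\ell\le\ell^{-2-d}$. Then there is a solution $\phi=\mathcal IF$ of*
$$
\partial_t\phi=\alpha\Delta\phi+V\phi+F\qquad\text{on }[-T,0)\times\mathbb R^2
$$
*such that $\phi(-T)$ is smooth and*
$$
\|\nabla^k\phi(t)\|_\infty\le C\ell^{-d-k},\qquad k=0,1,2.
$$
*The map $\mathcal I$ is real-linear.*

*Proof.* Extend $F$ by zero to $t<-T$. Put $\tau=-\log(-t)$, $y=x/\ell$ and $\phi=(-t)^{-b}\varphi(\tau,y)$. The equation becomes
$$
\partial_\tau\varphi=\big(\alpha\Delta-\tfrac12y\cdot\nabla-b\big)\varphi+V_0\varphi+\tilde F,
$$
where $V_0=-\beta Df(U)$, $\tilde F=(-t)^{1+b}F$ and $\|\tilde F(\tau)\|_\infty\le e^{-\delta\tau/2}$.

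Regard $C_0(\mathbb R^2;\mathbb C)$ as a real Banach space, complexified for spectral purposes. The operator in parentheses generates the strongly continuous semigroup
$$
\mathcal T_0(\tau)g(y)=e^{-b\tau}\big(e^{(1-e^{-\tau})\alpha\Delta}g\big)(e^{-\tau/2}y),\qquad\|\mathcal T_0(\tau)\|\le Ce^{-\tau/(2\sigma)}.
$$
Adding the bounded operator $V_0$ gives a semigroup $\mathcal T$ with
$$
\mathcal T(\tau)-\mathcal T_0(\tau)=\int_0^\tau\mathcal T(\tau-\tau')V_0\mathcal T_0(\tau')\,d\tau'.
$$
For $\tau'>0$ the operator $V_0\mathcal T_0(\tau')$ is compact by Arzelà–Ascoli, since $\mathcal T_0(\tau')$ smooths and $V_0$ vanishes at infinity. The integral of a strongly continuous family that is compact at interior times is compact [EN, Theorem C.7]. So $\mathcal T(1)$ has essential spectral radius at most $e^{-1/(2\sigma)}$, and its spectrum outside that radius is countable.

Choose $\delta\in(0,\frac1{4\sigma})$ so that the circle of radius $e^{-\delta/2}$ misses the spectrum of $\mathcal T(1)$. Let $\Pi$ be the Riesz projection for the spectrum outside this circle. It is real and commutes with $\mathcal T$, and $\mathcal T$ extends to a group on its range. Define
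$$
\mathcal K(\tau)=\mathcal T(\tau)(1-\Pi)\quad(\tau\ge0),\qquad\mathcal K(\tau)=-\mathcal T(\tau)\Pi\quad(\tau<0).
$$
The spectral radius formula gives $\|\mathcal K(\tau)\|\le Ce^{-\delta\tau/2-c'|\tau|}$ for some $c'>0$. Hence
$$
\varphi(\tau)=\int_{\mathbb R}\mathcal K(\tau-\tau')\tilde F(\tau')\,d\tau'
$$
is a mild solution on $\mathbb R$ with $\|\varphi(\tau)\|_\infty\le Ce^{-\delta\tau/2}$. Equivalently, $\|\phi(t)\|_\infty\le C\ell^{-d}$ for all $t<0$.

Duhamel's formula on $[2t,t]$ gives the bound for $k=1$. Thus $\|V\phi+F\|_\ell\le C\ell^{-2-d}$. A second use of Duhamel's formula, with $\|\nabla^2e^{s\alpha\Delta}g\|_\infty\le Cs^{-1+\varepsilon}[g]$, gives the bound for $k=2$.

Finally, for $t\le-T$ the function $\phi$ solves a homogeneous parabolic system with smooth coefficients. So $\phi(-T)$ is smooth. ∎

### 6.2. Gluing

**Proposition 6.2.** *There is $c_0>0$ with the following property. If $T^{\delta/2}(1+\|\Xi\|_{[-T,0]})\le c_0$, then (2.1) has a mild solution $v\in C([-T,0);\mathcal C^{2\varepsilon})$ with $v(-T)\in C^\infty(M)$ and*
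$$
\ell^{1/\sigma}|v(t,x_0)|\to|U(0)|\qquad\text{as }t\uparrow0.
$$

*Proof.* Put $h=\sqrt T$ and $\rho=\sqrt h$. On $[-T,0)$ we have $\ell\le h$ and $\rho\ge\ell^{1/2}$. Constants below are independent of $T$ and $\Xi$.

*The ansatz.* Use normal coordinates $x$ centred at $x_0$. Fix a cutoff $\tilde\chi$ supported in the chart and equal to $1$ near $x_0$. Let $\chi=\chi_0(x/\rho)$, where $\chi_0$ is a smooth cutoff with values in $[0,1]$, equal to $1$ on $\{|x|\le1\}$ and supported in $\{|x|<2\}$. For small $T$ we have $\chi\tilde\chi=\chi$.

Let $\mathcal Y$ be the Banach space of $\psi\in C([-T,0);\mathcal C^{2\varepsilon}(M))$ with
$$
\|\psi\|_{\mathcal Y}=\sup_t\ell^d\|\psi(t)\|_\ell<\infty.
$$
For $\psi$ in its unit ball, define
$$
\phi=\mathcal I(V\tilde\chi\psi),\qquad v=\chi(u_*+\phi)+\psi.
$$
By (6.1) and Lemma 6.1, $\|\nabla^k\phi\|_\infty\le C\ell^{-d-k}\|\psi\|_{\mathcal Y}$ for $k\le2$. Let primes denote the objects associated with a second element $\psi'$ of the ball. Then
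$$
\|v\|_\ell\le C\ell^{-1/\sigma},\qquad\|v-v'\|_\ell\le C\ell^{-d}\|\psi-\psi'\|_{\mathcal Y}.\tag{6.2}
$$

Put $\mathcal E(w)=\Delta_A(\chi w)-\chi\Delta w$ and
$$
\mathcal N(\psi)=f(v)-\chi f(u_*)-\chi Df(u_*)(\phi+\psi).
$$
Substituting the equations for $u_*$ and $\phi$ shows that $v$ solves (2.1) if
$$
\psi(t)=\int_{-T}^tS(t-s)\big[\alpha\mathcal E(u_*+\phi)-\beta\mathcal N(\psi)+P_\Xi(v)\big](s)\,ds.\tag{6.3}
$$
We show that the right side is a contraction of the unit ball.

*Geometric errors.* The metric is Euclidean at $x=0$, so
$$
|\mathcal E(w)|\le C\mathbf 1_{|x|\le2\rho}\big(|x||\nabla^2w|+\rho^{-1}|\nabla w|+\rho^{-2}|w|\big).
$$
In the chart, $|x|(1+|x|/\ell)^{-1/\sigma}\le C\ell^{1/\sigma}$. Also $\ell/\rho\le\ell^{1/2}$. Hence, using $2\delta\le\frac1{2\sigma}$,
$$
|\mathcal E(u_*)|\le C\ell^{-2-1/\sigma}\big(\ell^{1/\sigma}+\ell^{1/2}\big)\le Ch^\delta\ell^{-2-d}.
$$
The term $\mathcal E(\phi)$ is linear in $\psi$ and satisfies
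$$
|\mathcal E(\phi)|\le Ch^{1/2}\ell^{-2-d}\|\psi\|_{\mathcal Y}.
$$

*Nonlinear errors.* The term $\mathcal N(0)=(\chi^{2\sigma+1}-\chi)f(u_*)$ is supported in $\{|x|\ge\rho\}$. There $|u_*|\le C\rho^{-1/\sigma}\le C\ell^{-1/(2\sigma)}$, so
$$
|\mathcal N(0)|\le C\ell^{-1-1/(2\sigma)}\le Ch^\delta\ell^{-2-d}.
$$
On $\{|x|\le\rho\}$, $\mathcal N$ is the quadratic Taylor remainder of $f$ at $u_*$. Its pointwise Lipschitz constant in $(\phi,\psi)$ is at most $C\ell^{-(2\sigma-1)/\sigma}\ell^{-d}=C\ell^{-2+\delta}$. On the rest of $M$, that constant is at most $C(\ell^{-1}+\ell^{-2\sigma d})\le C\ell^{-2+\delta}$. Therefore
$$
|\mathcal N(\psi)-\mathcal N(\psi')|\le Ch^\delta\ell^{-2-d}\|\psi-\psi'\|_{\mathcal Y}.
$$

*Time integration.* For $\lambda<1<\lambda+\mu$ and $t<0$,
$$
\int_{-\infty}^t(t-s)^{-\lambda}|s|^{-\mu}\,ds=C|t|^{1-\lambda-\mu}.\tag{6.4}
$$
By (R2) and (6.4), a source bounded pointwise by $\ell^{-2-d}$ has a Duhamel integral of norm at most $C$ in $\mathcal Y$. So the first two terms of (6.3) have norm and Lipschitz constant at most $Ch^\delta$.

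*The noise term.* Write $\|\Xi\|=\|\Xi\|_{[-T,0]}$. By (2.3) and (6.2), $\|P_\Xi(v)(s)\|_{\mathcal C^{-\varepsilon}}\le C|\Xi(s)|\,|s|^{-1-\varepsilon}$. Then (R2), Hölder's inequality, (6.4) and (2.2) give
$$
\Big\|\int_{-T}^tS(t-s)P_\Xi(v)\,ds\Big\|_{\mathcal C^{2\varepsilon}}\le C\|\Xi\|\,\ell^{-5\varepsilon-2/q}\le C\|\Xi\|\,\ell^{-1/(2\sigma)}\le Ch^\delta\|\Xi\|\,\ell^{-d}.
$$
By (2.4) and (6.2), the same bound holds for differences, with the factor $\|\psi-\psi'\|_{\mathcal Y}$.

*Conclusion.* On the unit ball, the map (6.3) has norm and Lipschitz constant at most $Ch^\delta(1+\|\Xi\|)$. For small $c_0$ it has a fixed point. Since $\psi(-T)=0$, the datum $v(-T)=\chi(u_*+\phi)(-T)$ is smooth. Finally,
$$
v(t,x_0)=(-t)^{-b}U(0)+O\big(\ell^{-1/\sigma+\delta}\big).\qquad∎
$$

### 6.3. Proof of Theorem B

To obtain a smooth datum for $u$, put $\zeta(t)=S(t)\Psi(0)$ and $\tilde v=v+\zeta$. Then $\tilde v(0)=u_0$. Expanding the polynomials shows that $v$ solves (2.1) exactly when $\tilde v$ solves (2.1) with new coefficients $\tilde\Xi$. These are linear combinations of $1$ and the $\Xi_{jk}$, multiplied by monomials in $\zeta,\bar\zeta$ of degree at most $2m-1$.

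By (R1) and (R2), almost surely, for every small $\varepsilon'>0$,
$$
\|\zeta(t)\|_{\mathcal C^{2\varepsilon'}}\le Ct^{-3\varepsilon'/2}\|\Psi(0)\|_{\mathcal C^{-\varepsilon'}},\qquad\Xi\in L^{2q}([0,1];\mathcal C^{-\varepsilon'}).
$$
Taking $\varepsilon'$ small enough gives $\tilde\Xi\in L^q([0,1];\mathcal C^{-\varepsilon})$.

For every sufficiently small $T$, apply Proposition 6.2 to $\tilde\Xi(\cdot+T)$ and translate time back. This gives $\tilde v$ on $[0,T)$ with $u_0:=\tilde v(0)$ smooth. The function $v=\tilde v-\zeta$ lies in the uniqueness class of (R3) on every $[0,T']$ with $T'<T$. So $u=\Psi+v$ is the solution of (1.1) with datum $u_0$. Since $\zeta$ is bounded near time $T$,
$$
(T-t)^{1/(2\sigma)}|v(t,x_0)|\to|U(0)|>0.\qquad∎
$$

## References

[AG] Adimurthi, M. Grossi, *Asymptotic estimates for a two-dimensional problem with polynomial nonlinearity*, Proc. Amer. Math. Soc. 132 (2004).

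[AK] I. Aranson, L. Kramer, *The world of the complex Ginzburg–Landau equation*, Rev. Mod. Phys. 74 (2002).

[CCL] H. Chen, Y. Chen, Y. Liu, *Ergodicity for Ginzburg–Landau equation with complex-valued space-time white noise on two-dimensional torus*, arXiv:2408.11568.

[CG] I. Chevyrev, M. Gubinelli, *Large field problem in coercive singular PDEs*, arXiv:2510.20716.

[DF] J. Dahne, J.-L. Figueras, *Self-similar singular solutions to the nonlinear Schrödinger and the complex Ginzburg–Landau equations*, arXiv:2410.05480.

[DGL] C. Doering, J. Gibbon, C. D. Levermore, *Weak and strong solutions of the complex Ginzburg–Landau equation*, Physica D 71 (1994).

[DPW] J. Dávila, M. del Pino, J. Wei, *Singularity formation for the two-dimensional harmonic map flow into $S^2$*, Invent. Math. 219 (2020).

[EN] K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

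[GV] J. Ginibre, G. Velo, *The Cauchy problem in local spaces for the complex Ginzburg–Landau equation*, I: Physica D 95 (1996); II: Comm. Math. Phys. 187 (1997).

[Ma] T. Matsuda, *Global well-posedness of the two-dimensional stochastic complex Ginzburg–Landau equation with cubic nonlinearity*, arXiv:2003.01569.

[MZ] N. Masmoudi, H. Zaag, *Blow-up profile for the complex Ginzburg–Landau equation*, J. Funct. Anal. 255 (2008).

[O] OpenAI, *Stable self-similar blowup for a supercritical defocusing Schrödinger equation on the torus*, preprint, github.com/openai/math, 2026.

[PQS] P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations*, Indiana Univ. Math. J. 56 (2007).

[PS] P. Plecháč, V. Šverák, *On self-similar singular solutions of the complex Ginzburg–Landau equation*, Comm. Pure Appl. Math. 54 (2001).

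[RZ] T. Robert, Y. Zine, *Stochastic complex Ginzburg–Landau equation on compact surfaces*, arXiv:2502.21128.

[Tr] W. J. Trenberth, *Global well-posedness for the two-dimensional stochastic complex Ginzburg–Landau equation*, arXiv:1911.09246.
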